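\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\lin}{\ell^\infty}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\GL}{GL}

\title[Acyclicity of the automorphism group of a probability space]{Bounded and ordinary acyclicity of\\ the automorphism group of a probability space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
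We prove that the group of measure-preserving transformations of a standard atomless probability space, viewed as an abstract group, is acyclic and boundedly acyclic. For an infinite measure, acyclicity was proved by de la Harpe and McDuff in 1983, by a displacement argument that has no counterpart in finite measure.

We obtain the same conclusions for the isometry groups of the Urysohn space and sphere, and for the automorphism group of the random graph.

All these results follow from a criterion for Polish groups with ample generics. Its proof applies the generic semi-simplicial sets of Monod and Nariman to tuples that are generic in the sense of Baire category.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{acyclic} if its integral homology vanishes in every positive degree. It is \emph{boundedly acyclic} if the same holds for its bounded cohomology with real coefficients. Many large transformation groups, viewed without topology, have both properties. The model is the group of compactly supported homeomorphisms of $\bR^n$, treated by Mather~\cite{Ma} and by Matsumoto--Morita~\cite{MM}. De la Harpe and McDuff~\cite{HM} proved that the automorphism groups of an infinite set, of an infinite-dimensional Hilbert space and of an infinite Lebesgue measure space are acyclic. The list of boundedly acyclic groups has grown quickly in recent years; see e.g.\ \cite{FLM}, \cite{Mo22}, \cite{CFLM}, \cite{FMN}.

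These arguments need room. At some point, a subgroup is moved to arbitrarily many disjoint copies of its support, and the resulting commutation relations kill its cohomology. A finite invariant measure forbids such a displacement. \emph{This article settles the most basic case in which there is no room.}

\subsection{Probability spaces}
Let $(X,\mu)$ be a standard atomless probability space, for instance $[0,1]$ with Lebesgue measure. We write $\Aut(X,\mu)$ for the group of its measure-preserving transformations, modulo null sets. Fathi~\cite{Fa} proved in 1978 that this group is simple, so that its first homology vanishes. The theorem of de la Harpe--McDuff requires the measure to be infinite, and we know of no earlier result on $H_q(\Aut(X,\mu))$ for any $q\geq 2$.

In the bounded setting, the technique of~\cite{HM} was developed by Fournier-Facio, Monod and Nariman~\cite{FMN}. We also recall, without having been able to check their exact scope, results of L.~Bowen on bounded acyclicity for automorphism groups of measure spaces; nothing below depends on them.

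One could have expected many non-trivial classes, because an invariant probability measure allows one to produce cocycles by integration. This is the source of the quasimorphisms of Gambaudo--Ghys~\cite{GG} and of the higher classes of Brandenbursky--Marcinkowski~\cite{BM} and Nitsche~\cite{Ni}. For groups of area-preserving transformations of surfaces, Brandenbursky~\cite{Bra} has recently obtained infinite-dimensional bounded cohomology in every degree at least two. Our main result shows that nothing survives when only the measure is retained.

\begin{thm}\label{thm:main}
The group $\Aut(X,\mu)$ is acyclic and boundedly acyclic:
\[
H_q(\Aut(X,\mu);\bZ)=0 \quad\text{and}\quad H^q_b(\Aut(X,\mu);\bR)=0 \qquad\text{for all } q\geq 1.
\]
\end{thm}

Thus probability-preserving actions have no characteristic classes, bounded or not. Here are two concrete consequences.

\begin{cor}\label{cor:main}
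\begin{enumerate}[(i)]
\item Every central extension of $\Aut(X,\mu)$ splits.
\item Let $N$ be a closed connected oriented manifold of positive dimension which is an oriented boundary, for instance a surface. Every measure-preserving action of $\pi_1(N)$ on $(X,\mu)$ extends to an action of $\pi_1(W)$ on the same space, for some compact connected oriented manifold $W$ with $\partial W=N$.
\end{enumerate}
\end{cor}

\subsection{The Urysohn space and the random graph}
The method is not specific to measures. Recall that the Urysohn space $\bU_\infty$ is the complete separable metric space in which every one-point metric extension of a finite subspace is realised. The Urysohn sphere $\bU_1$ is its analogue among spaces of diameter at most one, and the random graph is its analogue among countable graphs.

\begin{thm}\label{thm:urysohn}
The isometry groups of $\bU_\infty$ and of $\bU_1$, and the automorphism group of the random graph, are acyclic and boundedly acyclic.
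\end{thm}

\subsection{Ample generics}
A Polish group $G$ has \emph{ample generics} if, for every $p\geq 1$, the diagonal conjugation action on $G^p$ has a comeagre orbit. The tuples in this orbit are called \emph{generic}. The notion is due to Hodges--Hodkinson--Lascar--Shelah~\cite{HHLS} and Kechris--Rosendal~\cite{KR}, who used it to prove the small index property and automatic continuity. We show that it also controls homology.

\begin{thm}\label{thm:criterion}
Let $\sC$ be a class of Polish groups with ample generics. Suppose that for every $G\in\sC$ and every $p\geq 1$, the centraliser in $G$ of a generic $p$-tuple is isomorphic to a member of $\sC$. Then every group in $\sC$ is acyclic and boundedly acyclic.
\end{thm}

The strategy comes from the computation by Monod and Nariman~\cite{MN} of the bounded cohomology of the homeomorphism groups of the circle and the disc. They let the group act on tuples of objects in general position. If any finitely many objects admit a further one in general position with all of them, then a limit along an ultrafilter gives a bounded contraction of the resulting semi-simplicial set. The bounded cohomology is then read off from the stabilisers and the orbits.

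We take as objects the elements of $G$ itself, and as general position genericity in the sense of Baire. Two further steps replace displacement. First, we let $G\times G$ act, on the left and on the right. There is then one orbit in each dimension, and the stabiliser of a vertex is the diagonal. If the other stabilisers contribute nothing, then all the homology of $G\times G$ comes from the diagonal, which forces that of $G$ to vanish. Second, the other stabilisers are centralisers of generic tuples. They enter only in lower degrees and can be handled by induction.

The group $\Aut(X,\mu)$ does not have ample generics; only an approximate version holds~\cite{BBM}. However, each of its countable subgroups lies in a subgroup to which Theorem~\ref{thm:criterion} applies, and this is enough.

\section{Notation and background results}\label{sec:background}

Homology has coefficients in $\bZ$ and bounded cohomology has coefficients in $\bR$, unless a module is specified. Both always refer to the abstract group. Topologies serve only to speak of Baire category. We write $F_p$ for the free group on $t_1,\dots,t_p$.

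The bounded cohomology $H^\bullet_b(\Gamma,E)$ of a group $\Gamma$ is computed by the complex $\lin(\Gamma^{\bullet+1},E)^\Gamma$. For a subgroup $\Gamma_0<\Gamma$, there is an Eckmann--Shapiro isomorphism
\begin{equation}\label{eq:shapiro}
H^r_b\big(\Gamma,\lin(\Gamma/\Gamma_0)\big)\cong H^r_b(\Gamma_0),
\end{equation}
under which the inclusion of the constants induces the restriction map~\cite[\S10.1]{Mo01}.

\begin{thm}[Kuratowski--Ulam, {\cite[8.41]{Ke}}]\label{thm:KU}
Let $Y,Z$ be Polish spaces and let $A\se Y\times Z$ be comeagre. Then $\{y : (y,z)\in A\}$ is comeagre in $Y$ for comeagre many $z\in Z$.\qed
\end{thm}

By a \textbf{class of finite structures} we mean a class $\sF$ of finite structures in a countable language which is closed under isomorphisms and substructures and has countably many isomorphism types. We also require an initial member, embedding uniquely in every other one. In our examples this is the empty space or the Boolean algebra $\{0,1\}$. The class has \textbf{amalgamation} if any two embeddings $A\to B$ and $A\to C$ can be completed to a commutative square of embeddings in $\sF$.

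\begin{thm}[Fra\"{\i}ss\'e, {\cite[\S7.1]{Ho}}]\label{thm:fraisse}
If $\sF$ has amalgamation, then there is a structure $M$, unique up to isomorphism, with the following properties:
\begin{enumerate}[(i)]
\item $M$ is the union of an increasing sequence of members of $\sF$;
\item if $A\se B$ are in $\sF$, then every embedding $A\to M$ extends to $B$.
\end{enumerate}
Moreover, every isomorphism between finite substructures of $M$ extends to an automorphism of $M$.\qed
\end{thm}

We call $M$ the \textbf{limit} of $\sF$, property~(ii) the \textbf{extension property}, and the last statement \textbf{homogeneity}. The group $\Aut(M)$ is Polish for the topology of pointwise convergence on the discrete set $M$.

The next theorem is used only in Section~\ref{sec:metric}.

\begin{thm}[Ribes--Zalesskii~\cite{RZ}]\label{thm:RZ}
A product $H_1\cdots H_m$ of finitely generated subgroups of $F_p$ is closed in the profinite topology.\qed
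\end{thm}

Finally, we record how to pass from subgroups to the whole group.

\begin{lem}\label{lem:countable}
Suppose that every countable subgroup of a group $G$ is contained in a subgroup which is acyclic and boundedly acyclic. Then $G$ is acyclic and boundedly acyclic.
\end{lem}

\begin{proof}
A cycle of the bar complex involves finitely many group elements, so acyclicity is clear.

Let $c\in\lin(G^q)$ be an inhomogeneous cocycle, with $q\geq 1$. For a subgroup $H$, let $m(H)\in[0,\infty]$ be the infimum of the norms of the bounded primitives of $c|_H$. The function $m$ is non-decreasing in $H$, and by hypothesis it is finite on countable subgroups. Its supremum $m_0$ over the finitely generated subgroups is therefore finite: otherwise, a sequence of them would generate a countable subgroup with $m=\infty$.

For each finitely generated $H$, choose a primitive of $c|_H$ of norm at most $m_0+1$ and extend it by zero. The pointwise limit of these functions along a cofinal ultrafilter on the directed set of finitely generated subgroups is a bounded primitive of $c$.
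\end{proof}

\section{The semi-simplicial set of generic tuples}\label{sec:generic}

In this section, $G$ is a Polish group with ample generics. We write $O_p\se G^p$ for the comeagre orbit and $Z_p<G$ for the centraliser of a tuple in $O_p$. The group $\Gamma=G\times G$ acts on $G^{p+1}$ by
\[
(a,b)\cdot(g_0,\dots,g_p)=(ag_0b^{-1},\dots,ag_pb^{-1}).
\]

\begin{defn}
We set $Y_0=G$ and, for $p\geq 1$,
\[
Y_p=\big\{(g_0,\dots,g_p)\in G^{p+1} : (g_0^{-1}g_1,\dots,g_0^{-1}g_p)\in O_p\big\}.
\]
For $\sigma\in Y_p$, we put $C(\sigma)=\{g\in G : (g,\sigma)\in Y_{p+1}\}$.
\end{defn}

\begin{lem}\label{lem:generic}
\begin{enumerate}[(i)]
\item The set $Y_p$ is comeagre in $G^{p+1}$ and is a single $\Gamma$-orbit. The stabiliser of $1\in Y_0$ is the diagonal of $G\times G$. For $p\geq 1$, the stabiliser of a point of $Y_p$ is isomorphic to $Z_p$.
\item The maps $d_i$ that omit one coordinate make $Y_\bullet$ a semi-simplicial set.
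\item The set $C(\sigma)$ is comeagre in $G$ for every $\sigma\in Y_p$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The homeomorphism $(g_0,\dots,g_p)\mapsto(g_0;g_0^{-1}g_1,\dots,g_0^{-1}g_p)$ sends $Y_p$ to $G\times O_p$, which is comeagre. The element $(a,b)$ conjugates the last $p$ coordinates by $b$, so $Y_p$ is invariant. Every point of $Y_p$ can be moved to one with $g_0=1$. The elements of $\Gamma$ that preserve this condition form the diagonal, which acts on the other coordinates by conjugation. This gives transitivity and the stabilisers.

(ii) For $p\geq 1$, the set $d_i^{-1}(Y_{p-1})\se G^{p+1}$ is comeagre, and hence meets $Y_p$. It is also $\Gamma$-invariant, and hence contains $Y_p$.

(iii) By Theorem~\ref{thm:KU} applied to $Y_{p+1}$, the statement holds for at least one $\sigma\in Y_p$. Since $C((a,b)\cdot\sigma)=aC(\sigma)b^{-1}$, it holds for all of them.
\end{proof}

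Part~(iii) shows that finitely many simplices always have a common cone point. This is the genericity condition of~\cite[Def.~3.1]{MN}, for a relation between vertices and simplices rather than a binary relation. The argument of~\cite[Prop.~3.2]{MN} applies to it as follows.

\begin{prop}\label{prop:acyclic}
The augmented chain complex $\bZ[Y_\bullet]\to\bZ$ is exact. The complex
\[
0\longrightarrow\bR\longrightarrow\lin(Y_0)\longrightarrow\lin(Y_1)\longrightarrow\cdots
\]
has a contracting homotopy by linear maps of norm at most one.
\end{prop}

\begin{proof}
Let $z=\sum_j n_j\sigma_j$ be a reduced cycle. By Baire's theorem there is $g\in\bigcap_j C(\sigma_j)$, and $z$ is the boundary of $\sum_j n_j\,(g,\sigma_j)$.

For the second statement, choose an ultrafilter $\mathscr U$ on $G$ containing all comeagre sets. Let $Y_{-1}$ consist of the empty tuple. For $p\geq -1$, $f\in\lin(Y_{p+1})$ and $\sigma\in Y_p$, put
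\[
(hf)(\sigma)=\lim_{g\to\mathscr U}f(g,\sigma).
\]
This makes sense because $f(g,\sigma)$ is bounded and is defined for comeagre many $g$. For $f\in\lin(Y_p)$ and $g\in C(\sigma)$ we have
\[
(df)(g,\sigma)=f(\sigma)-\sum_{i=0}^p(-1)^i f(g,d_i\sigma).
\]
Taking the limit gives $hd+dh=\mathrm{Id}$.
\end{proof}

We can now bound the homology of $G$ by that of the centralisers in lower degrees. The double complex in the second half of the proof is the one of~\cite[Thm.~3.3]{MN}, but here we make no assumption on the stabiliser of a vertex.

\begin{thm}\label{thm:step}
Let $G$ be a Polish group with ample generics and let $q\geq 1$.
\begin{enumerate}[(i)]
\item If $H_{q-p}(Z_p)=0$ for all $1\leq p<q$, then $H_q(G)=0$.
\item If $H_b^{q-p}(Z_p)=0$ for all $1\leq p<q$, then $H_b^q(G)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Delta\colon G\to\Gamma$ for the diagonal, $\iota\colon G\to\Gamma$ for the inclusion of the first factor, and $\pi_1,\pi_2\colon\Gamma\to G$ for the projections. Set $Z_0=G$.

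(i) By Proposition~\ref{prop:acyclic}, $\bZ[Y_\bullet]$ is a resolution of $\bZ$ by $\Gamma$-modules. With Shapiro's lemma and Lemma~\ref{lem:generic}, we obtain a spectral sequence \cite[VII.5]{Bro}
\[
E^1_{p,r}=H_r\big(\Gamma,\bZ[Y_p]\big)\cong H_r(Z_p)\ \Longrightarrow\ H_{p+r}(\Gamma),
\]
whose edge map $E^1_{0,q}\to H_q(\Gamma)$ is $\Delta_*$. The row $r=0$ has one copy of $\bZ$ in each degree, and the differential leaving degree $p\geq 1$ is multiplication by $\sum_{i=0}^p(-1)^i$. Hence $E^2_{q,0}=0$. The terms $E^1_{p,q-p}$ with $1\leq p<q$ vanish by hypothesis. It follows that $\Delta_*\colon H_q(G)\to H_q(\Gamma)$ is onto.

Given $z\in H_q(G)$, write $\iota_*z=\Delta_*z'$. Applying $\pi_1$ gives $z=z'$, and applying $\pi_2$ gives $z'=0$.

(ii) Consider the double complex
\[
L^{p,r}=\lin\big(\Gamma^{r+1},\lin(Y_p)\big)^\Gamma\qquad(p,r\geq 0).
\]
Setting the first variable equal to $1$ identifies $L^{p,r}$ with $\lin(\Gamma^r,\lin(Y_p))$, compatibly with the differential of $Y_\bullet$. The bounded homotopy of Proposition~\ref{prop:acyclic}, applied pointwise, shows that $L^{\bullet,r}$ is a resolution of $\lin(\Gamma^{r+1})^\Gamma$. Thus the total complex computes $H^\bullet_b(\Gamma)$. By~\eqref{eq:shapiro}, the other filtration gives a spectral sequence
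\[
E_1^{p,r}=H^r_b\big(\Gamma,\lin(Y_p)\big)\cong H^r_b(Z_p)\ \Longrightarrow\ H^{p+r}_b(\Gamma),
\]
whose edge map $H^q_b(\Gamma)\to E_1^{0,q}$ is $\Delta^*$. As before, $E_2^{q,0}=0$, and $E_1^{p,q-p}=0$ for $1\leq p<q$. Hence $\Delta^*$ is injective in degree $q$.

Given $\omega\in H^q_b(G)$, the class $\pi_1^*\omega-\pi_2^*\omega$ lies in the kernel of $\Delta^*$ and is therefore zero. Applying $\iota^*$ gives $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We prove by induction on $q\geq 1$ that $H_q(G)$ and $H^q_b(G)$ vanish for all $G\in\sC$ simultaneously. The hypotheses of Theorem~\ref{thm:step} are empty when $q=1$. In general they concern members of $\sC$ in degrees $1,\dots,q-1$, and hold by the induction hypothesis.
\end{proof}

\section{Automorphisms of Fra\"{\i}ss\'e limits}\label{sec:fraisse}

We now construct classes of groups satisfying the hypothesis of Theorem~\ref{thm:criterion}. The centraliser of a tuple of automorphisms is the automorphism group of a structure with a group action, so we carry a group action along from the start.

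Let $\sF$ be a class of finite structures and let $\Lambda$ be a finitely generated group. We denote by $\sF_\Lambda$ the class of members of $\sF$ endowed with an action of $\Lambda$ by automorphisms. After adding one function symbol for each element of $\Lambda$, this is again a class of finite structures. Its substructures are the invariant ones and its embeddings are the equivariant ones.

\begin{defn}\label{defn:extensible}
The class $\sF$ is \textbf{equivariantly extensible} if the following hold for every finite group $Q$.
\begin{enumerate}
\item[(A)] The class $\sF_Q$ has amalgamation.
\item[(E)] Let $A\in\sF_Q$ and let $\varphi_1,\dots,\varphi_p$ be equivariant isomorphisms between invariant substructures of $A$. Then $A$ embeds in some $B\in\sF_Q$ on which all the $\varphi_i$ extend to equivariant automorphisms.
\end{enumerate}
\end{defn}

Finitely many actions of $\Lambda$ on finite structures factor through a common finite quotient. Hence (A) and (E) then hold for every finitely generated group $\Lambda$ in place of $Q$. In particular $\sF_\Lambda$ has a limit $M_\Lambda$. We write $G_\Lambda=\Aut(M_\Lambda)$; by definition, its elements commute with $\Lambda$.

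For trivial $\Lambda$, the existence of ample generics in the next statement is the argument of~\cite{HHLS} and~\cite{KR}; see~\cite{Ro} for generic actions of other groups. What we need in addition is that the family of all $G_\Lambda$ is closed under passing to generic centralisers.

\begin{prop}\label{prop:fraisse}
Let $\sF$ be equivariantly extensible and let $\Lambda$ be finitely generated. Then $G_\Lambda$ has ample generics, and the centraliser of a generic $p$-tuple is isomorphic to $G_{\Lambda\times F_p}$.
\end{prop}

\begin{proof}
Write $M=M_\Lambda$ and $\Lambda'=\Lambda\times F_p$. A tuple $\bar g\in G_\Lambda^p$ extends the action of $\Lambda$ on $M$ to an action of $\Lambda'$; we denote the resulting structure by $(M,\bar g)$. Two tuples are conjugate if and only if the corresponding structures are isomorphic, and the centraliser of $\bar g$ is $\Aut(M,\bar g)$. It therefore suffices to show that $(M,\bar g)\cong M_{\Lambda'}$ for comeagre many $\bar g$. We check the two conditions of Theorem~\ref{thm:fraisse}.

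In this proof, substructures of $M$ are understood to be $\Lambda$-invariant. A basis for the topology of $G_\Lambda^p$ is given by the sets
\[
U(A,\bar g)=\{\bar h : h_i|_A=g_i|_A \text{ for all } i\},
\]
where $A\se M$ is a finite substructure.

\smallskip
\emph{Step 1. Every $U(A,\bar g)$ contains a tuple preserving a finite substructure that contains $A$.}

Let $A_1\se M$ be a finite substructure containing $A$ and all $g_iA$. Apply~(E) to $A_1$ and to the isomorphisms $g_i\colon A\to g_iA$. We obtain $B\supseteq A_1$ with automorphisms extending them. By the extension property we can assume that $B\se M$. By homogeneity, these automorphisms of $B$ extend to elements $h_i\in G_\Lambda$. The tuple $\bar h$ is as required.

It follows that, for each finite $A$, the tuples preserving some finite substructure containing $A$ form a dense set, which is clearly open. There are countably many $A$. Hence, for comeagre many $\bar g$, the structure $(M,\bar g)$ is an increasing union of members of $\sF_{\Lambda'}$.

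\smallskip
\emph{Step 2. For comeagre many $\bar g$, the structure $(M,\bar g)$ has the extension property for $\sF_{\Lambda'}$.}

Fix $A\se A'$ in $\sF_{\Lambda'}$ and a $\Lambda$-equivariant embedding $e\colon A\to M$. Up to isomorphism there are countably many such data. Let $D$ be the set of tuples $\bar g$ for which either $e\colon A\to(M,\bar g)$ is not $\Lambda'$-equivariant, or $e$ extends to a $\Lambda'$-equivariant embedding of $A'$. Each alternative is witnessed by finitely many values of $\bar g$, so $D$ is open. It remains to prove that $D$ is dense.

By Step~1, any non-empty open set contains a set $U(B,\bar h)$, where $B\supseteq e(A)$ is finite and preserved by $\bar h$. If $e$ is not $\Lambda'$-equivariant for $\bar h$, then $\bar h\in D$. Otherwise $e\colon A\to(B,\bar h)$ is an embedding in $\sF_{\Lambda'}$. By~(A), we can amalgamate $(B,\bar h)$ and $A'$ over $A$ into some $B'\in\sF_{\Lambda'}$. By the extension property of $M$, we can realise $B'$, with its $\Lambda$-action, as a substructure of $M$ containing $B$. By homogeneity, the automorphisms $t_1,\dots,t_p$ of $B'$ extend to a tuple $\bar k\in G_\Lambda^p$. Then $\bar k$ lies in $U(B,\bar h)\cap D$.
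\end{proof}

Applying Theorem~\ref{thm:criterion} to the class of all $G_\Lambda$, we obtain:

\begin{cor}\label{cor:fraisse}
If $\sF$ is equivariantly extensible, then the automorphism group of its limit is acyclic and boundedly acyclic. So is $G_\Lambda$ for every finitely generated group $\Lambda$.\qed
\end{cor}

\section{Automorphisms of a probability space}\label{sec:measure}

Fix a countable subfield $V\se\bR$. Let $\sF(V)$ be the class of finite Boolean algebras with a probability measure that takes its values in $V$ and is positive on non-zero elements. The measure is encoded by one unary predicate for each value.

Passing to atoms, a member of $\sF(V)_Q$ is a finite $Q$-set with invariant positive weights in $V$ of total mass one. Embeddings of algebras correspond to equivariant measure-preserving surjections in the opposite direction.

When the weights are rational and $Q$ is trivial, condition~(E) is obtained by cutting all atoms into pieces of equal measure, as in~\cite{KR}. For irrational weights we use the following standard fact.

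\begin{lem}\label{lem:cone}
Let $w_1,\dots,w_m$ be positive real numbers. Their $\bQ$-span $W$ has a basis consisting of positive numbers, in which all the coordinates of each $w_i$ are positive integers.
\end{lem}

\begin{proof}
Let $\lambda\colon W\otimes_\bQ\bR\to\bR$ be the linear form extending the inclusion of $W$. The rays through the $w_i$ meet the affine hyperplane $\{\lambda=1\}$ in finitely many points. Choose a simplex of full dimension in this hyperplane containing these points in its relative interior. Its vertices form a basis of $W\otimes_\bQ\bR$ on which $\lambda$ is positive, and in which every $w_i$ has positive coordinates. These conditions are open and $W$ is dense in $W\otimes_\bQ\bR$, so we can choose such a basis in $W$. The coordinates are then rational, and we divide the basis by a common denominator.
\end{proof}

\begin{prop}\label{prop:measure}
The class $\sF(V)$ is equivariantly extensible.
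\end{prop}

\begin{proof}
For~(A), let $\Omega_1\to\Omega_0$ and $\Omega_2\to\Omega_0$ be equivariant measure-preserving surjections. On the fibre product, give a pair $(\omega_1,\omega_2)$ above $\omega_0$ the weight
\[
\mu(\omega_1)\,\mu(\omega_2)/\mu(\omega_0).
\]
These weights lie in the field $V$ and are invariant under the diagonal action. Both projections preserve the measure.

For~(E), let $\Omega$ be the set of atoms of $A\in\sF(V)_Q$. By Lemma~\ref{lem:cone}, there are positive $v_1,\dots,v_r\in V$, linearly independent over $\bQ$, such that
\[
\frac{\mu(\omega)}{|Q|}=\sum_{j=1}^r n_j(\omega)\,v_j\qquad(\omega\in\Omega)
\]
for positive integers $n_j(\omega)$. By linear independence, each $n_j$ is a $Q$-invariant function on $\Omega$. Define
\[
\Omega^*=\big\{(\omega,j,k,u) : \omega\in\Omega,\ 1\leq j\leq r,\ 1\leq k\leq n_j(\omega),\ u\in Q\big\}.
\]
We say that $(\omega,j,k,u)$ has \emph{type} $j$ and we give it the weight $v_j$. The group $Q$ acts freely on $\Omega^*$ by $s\cdot(\omega,j,k,u)=(s\omega,j,k,su)$. The projection $\Omega^*\to\Omega$ is equivariant and measure-preserving. Thus $A$ embeds in the algebra $B\in\sF(V)_Q$ of subsets of $\Omega^*$.

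Let $\varphi\colon A'\to A''$ be any equivariant isomorphism between invariant subalgebras of $A$. We claim that it extends to $B$. For $a\in A$, let $\Omega^*_j(a)$ be the set of points of type $j$ above $a$, so that $\mu(a)=\sum_j|\Omega^*_j(a)|\,v_j$. Let $a$ be an atom of $A'$. Since $\mu(a)=\mu(\varphi a)$, linear independence gives
\[
|\Omega^*_j(a)|=|\Omega^*_j(\varphi a)|\qquad\text{for all } j.
\]
The elements $a$ and $\varphi a$ have the same stabiliser $Q_a$, which acts freely on both of these sets. There is therefore a $Q_a$-equivariant bijection $\Omega^*_j(a)\to\Omega^*_j(\varphi a)$.

Choose such bijections for all $j$ and for one atom $a$ in each $Q$-orbit, and transport them by $Q$ to the other atoms of $A'$. The atoms of $A'$ partition $\Omega^*$, and so do their images under $\varphi$. We thus obtain an equivariant permutation of $\Omega^*$ which preserves types, and hence weights. The induced automorphism of $B$ extends $\varphi$.
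\end{proof}

Let us call a countable Boolean algebra $\sB$ with a finitely additive probability measure \textbf{$V$-divisible} if the following hold:
\begin{itemize}
\item the measure takes its values in $V$ and is positive on non-zero elements;
\item for all $b\in\sB$ and $v\in V$ with $0<v<\mu(b)$, there is $b'\leq b$ in $\sB$ with $\mu(b')=v$.
\end{itemize}
Such an algebra has the extension property for $\sF(V)$, since the atoms of a finite subalgebra can be split one piece at a time. It is therefore the limit of $\sF(V)$, and Corollary~\ref{cor:fraisse} yields:

\begin{thm}\label{thm:divisible}
The group of measure-preserving automorphisms of a $V$-divisible algebra is acyclic and boundedly acyclic.\qed
\end{thm}

For example, the clopen algebra of the profinite completion $\widehat{\bZ}$, with Haar measure, is $\bQ$-divisible. Thus the theorem applies to the group of all measure-preserving homeomorphisms of this Cantor set.

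\begin{proof}[Proof of Theorem~\ref{thm:main}]
We identify $\Aut(X,\mu)$ with the automorphism group of the measure algebra $\mathscr M$ of $(X,\mu)$, see~\cite[17.46]{Ke}. Recall that $\mathscr M$ is a complete separable metric space for the distance $\mu(a\mathbin{\triangle}b)$, and that the Boolean operations are uniformly continuous.

Let $H<\Aut(X,\mu)$ be a countable subgroup. We construct increasing sequences of countable $H$-invariant subalgebras $\sB_n\se\mathscr M$ and of countable fields $V_n\se\bR$. Start with any countable dense $H$-invariant subalgebra $\sB_0$. Given $\sB_n$, let $V_n$ be the field generated by $\mu(\sB_n)$. For each $b\in\sB_n$ and each $v\in V_n$ with $0<v<\mu(b)$, choose an element of $\mathscr M$ of measure $v$ below $b$; this is possible because $\mu$ has no atoms. Let $\sB_{n+1}$ be generated by $\sB_n$ and the $H$-translates of these elements.

The union $\sB$ of the $\sB_n$ is countable, dense and $H$-invariant. It is $V$-divisible for the countable field $V=\bigcup_n V_n$. Every measure-preserving automorphism of $\sB$ is an isometry, and so extends uniquely to an automorphism of $\mathscr M$. Hence $\Aut(\sB,\mu)$ is a subgroup of $\Aut(X,\mu)$ containing $H$. It is acyclic and boundedly acyclic by Theorem~\ref{thm:divisible}. Lemma~\ref{lem:countable} completes the proof.
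\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write $G=\Aut(X,\mu)$. By universal coefficients, $H^2(G,A)=0$ for every trivial module $A$, which is~(i).

By the Atiyah--Hirzebruch spectral sequence, the map from $BG$ to a point induces an isomorphism on oriented bordism. Since $N$ bounds, the map $N\to BG$ classifying the given action extends over a compact oriented manifold with boundary $N$. Taking the component $W$ that contains $N$ and passing to fundamental groups gives~(ii).
\end{proof}

\section{Isometries of Urysohn spaces and the random graph}\label{sec:metric}

Let $V$ be a non-zero countable subgroup of $\bR$, and let $D$ be either a positive element of $V$ or $\infty$. Let $\sF(V,D)$ be the class of finite metric spaces with distances in $R=V\cap[0,D]$.

For trivial $Q$, condition~(E) for these classes goes back to Hrushovski~\cite{Hr} in the case of graphs and to Solecki~\cite{So} in the case of metric spaces. The proof below is the profinite argument of Herwig--Lascar~\cite{HL} and Rosendal~\cite{Ro}, applied to the group $Q\times F_p$.

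\begin{prop}\label{prop:metric}
The class $\sF(V,D)$ is equivariantly extensible.
\end{prop}

\begin{proof}
For~(A), let $B$ and $C$ be finite $Q$-spaces intersecting in $A$. If $A$ is non-empty, define
\[
d(b,c)=\min\Big(D,\ \min_{a\in A}\big(d(b,a)+d(a,c)\big)\Big)\qquad(b\in B,\ c\in C).
\]
If $A$ is empty, let $d(b,c)$ be a fixed positive element of $R$ which is at least the diameter of $B$ and of $C$. In both cases we obtain an invariant metric on $B\cup C$ with values in $R$.

We turn to~(E), and may assume that $A$ is non-empty. By~(A), the limit $M_Q$ exists. We embed $A$ in it and extend each $\varphi_i$ to an equivariant isometry by homogeneity. This defines an isometric action of $\Pi=Q\times F_p$ on $M_Q$, in which $t_i$ extends $\varphi_i$.

Let $S=Q\cup\{t_1^{\pm1},\dots,t_p^{\pm1}\}$. Consider the finite graph on $A$ with an edge labelled $s$ from $a$ to $sa$ whenever $s\in S$ and $a,sa\in A$. Let $L(a,b)\se\Pi$ be the set of products $s_m\cdots s_1$ of the successive labels $s_1,\dots,s_m$ along the paths from $a$ to $b$. Every element of $L(a,b)$ sends $a$ to $b$. The set $L(a,a)$ is a finitely generated subgroup, and $L(a,b)$ is empty or a coset of it.

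Call a sequence $a_0,b_0,\dots,a_k,b_k$ in $A$ a \emph{shortcut} if $b_{i-1}\neq a_i$ for $1\leq i\leq k$ and
\[
\sum_{i=1}^k d(b_{i-1},a_i)<d(a_0,b_k).
\]
There are finitely many shortcuts, since their length is bounded. To a shortcut we associate the set $P=L(a_k,b_k)\cdots L(a_0,b_0)$. For $\gamma\in P$, the triangle inequality in $M_Q$ gives $d(\gamma a_0,b_k)\leq\sum_i d(b_{i-1},a_i)$. Hence $1\notin P$.

Every finitely generated subgroup of $\Pi$ is a finite union of cosets of a finitely generated subgroup of the normal subgroup $F_p$. Thus $P$ is a finite union of translates of products of finitely generated subgroups of $F_p$. By Theorem~\ref{thm:RZ}, it is closed in the profinite topology of $\Pi$. We can therefore choose a normal subgroup $\Pi_0\lhd\Pi$ of finite index which is disjoint from the sets $P$ of all shortcuts.

Now consider the finite set $(\Pi/\Pi_0)\times A$ with the following weighted edges:
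\begin{itemize}
\item an edge of length $d(a,b)$ between $(\gamma,a)$ and $(\gamma,b)$, for $a\neq b$;
\item an edge of length $0$ between $(\gamma,a)$ and $(\gamma s^{-1},sa)$, for $s\in S$ and $a,sa\in A$.
\end{itemize}
Truncate the path distance at some positive $\delta\in R$ which is at least the diameter of $A$, and let $B$ be the associated metric space. Its distances lie in $R$, and $\Pi$ acts on it by isometries through left multiplication. The map $j\colon A\to B$ given by $j(a)=[1,a]$ satisfies $s\,j(a)=j(sa)$ whenever $s\in S$ and $a,sa\in A$. So $j$ is $Q$-equivariant, and $t_i$ acts on $B$ as an equivariant extension of $\varphi_i$.

It remains to see that $j$ is isometric. Clearly it does not increase distances. Suppose that some path from $(1,a)$ to $(1,b)$ has length less than $d(a,b)$. Cutting it at its edges of positive length yields a shortcut with $a_0=a$ and $b_k=b$, together with elements $\gamma_i\in L(a_i,b_i)$. The first coordinate of the end of the path is the class of $\gamma_0^{-1}\cdots\gamma_k^{-1}$. Hence $\gamma_k\cdots\gamma_0\in\Pi_0\cap P$, contrary to the choice of $\Pi_0$.
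\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:urysohn}]
A graph is the same thing as a metric space with distances in $\{0,1,2\}$, the edges being the pairs at distance one. The random graph is thus the limit of $\sF(\bZ,2)$, and Corollary~\ref{cor:fraisse} applies to it.

Now let $D\in\{1,\infty\}$ and let $H<\Iso(\bU_D)$ be countable. Start with a countable dense $H$-invariant subset $M_0\se\bU_D$. Given $M_n$, let $V_n<\bR$ be generated by $1$ and the distances in $M_n$. For each one-point extension in $\sF(V_n,D)$ of a finite subset of $M_n$, choose a point of $\bU_D$ realising it. Let $M_{n+1}$ consist of $M_n$ and the $H$-orbits of these points.

The union $M$ of the $M_n$ is countable, dense and $H$-invariant. It is the limit of $\sF(V,D)$ for $V=\bigcup_nV_n$. Its isometries extend uniquely to $\bU_D$, so that $H<\Iso(M)<\Iso(\bU_D)$. We conclude by Proposition~\ref{prop:metric}, Corollary~\ref{cor:fraisse} and Lemma~\ref{lem:countable}.
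\end{proof}

\section{Further comments and questions}

\subsection{The role of the centralisers}
Ample generics alone do not imply acyclicity. Let $E$ be a vector space of countably infinite dimension over a finite field with more than two elements. The group $\GL(E)$ has ample generics. Indeed, for trivial $\Lambda$ the proof of Proposition~\ref{prop:fraisse} uses only the extension of partial linear isomorphisms and the amalgamation of finite modules. The quotient of $\GL(E)$ by the finite group of scalars then has ample generics as well. But $\GL(E)$ is perfect by Theorem~\ref{thm:step}, so it is a non-split central extension of this quotient. The quotient therefore has non-zero second homology.

This obstruction is invisible to bounded cohomology. Since $H^1_b$ vanishes for every group, Theorem~\ref{thm:step} gives the following without any hypothesis on centralisers.

\begin{cor}
Every Polish group $G$ with ample generics satisfies $H^2_b(G)=0$.\qed
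\end{cor}

\subsection{Questions}
We do not know how far this extends.

\begin{quest}
Is every Polish group with ample generics boundedly acyclic?
\end{quest}

De la Harpe and McDuff also treated the unitary groups of properly infinite von Neumann algebras. In the finite case, the trace is a continuous conjugacy invariant, so that there are no generic elements for the usual Polish topology. The same is true of the full group of a probability-preserving equivalence relation.

\begin{quest}
Is the unitary group of the hyperfinite $\mathrm{II}_1$ factor acyclic, or boundedly acyclic? What about the full group of the hyperfinite ergodic probability-preserving equivalence relation?
\end{quest}

Finally, Mather's theorem and Theorem~\ref{thm:main} treat the topology and the measure of a ball separately. It is natural to combine them.

\begin{quest}
For $n\geq 3$, is the group of compactly supported measure-preserving homeomorphisms of the open unit ball of $\bR^n$ acyclic?
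\end{quest}

\begin{thebibliography}{HHLS}

\bibitem[BBM]{BBM} I.~Ben Yaacov, A.~Berenstein and J.~Melleray, \emph{Polish topometric groups}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[Bra]{Bra} M.~Brandenbursky, \emph{Bounded cohomology of transformation groups in all degrees}, arXiv:2610.11327.

\bibitem[BM]{BM} M.~Brandenbursky and M.~Marcinkowski, \emph{Bounded cohomology of transformation groups}, Math. Ann. 382 (2022).

\bibitem[Bro]{Bro} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem[CFLM]{CFLM} C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha and M.~Moraschini, \emph{An algebraic criterion for the vanishing of bounded cohomology}, preprint, 2023.

\bibitem[Fa]{Fa} A.~Fathi, \emph{Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple}, Israel J. Math. 29 (1978).

\bibitem[FLM]{FLM} F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, \emph{Bounded cohomology and binate groups}, J. Aust. Math. Soc. 115 (2023).

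\bibitem[FMN]{FMN} F.~Fournier-Facio, N.~Monod and S.~Nariman, \emph{The bounded cohomology of transformation groups of Euclidean spaces and discs}, with an appendix by A.~Kupers, preprint, 2024.

\bibitem[GG]{GG} J.-M. Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[HM]{HM} P.~de la Harpe and D.~McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. 58 (1983).

\bibitem[HL]{HL} B.~Herwig and D.~Lascar, \emph{Extending partial automorphisms and the profinite topology on free groups}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[Ho]{Ho} W.~Hodges, \emph{Model theory}, Cambridge University Press, 1993.

\bibitem[HHLS]{HHLS} W.~Hodges, I.~Hodkinson, D.~Lascar and S.~Shelah, \emph{The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph}, J. London Math. Soc. 48 (1993).

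\bibitem[Hr]{Hr} E.~Hrushovski, \emph{Extending partial isomorphisms of graphs}, Combinatorica 12 (1992).

\bibitem[Ke]{Ke} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Math. 156, Springer, 1995.

\bibitem[KR]{KR} A.~S. Kechris and C.~Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. London Math. Soc. 94 (2007).

\bibitem[Ma]{Ma} J.~N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem[MM]{MM} S.~Matsumoto and S.~Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem[Mo01]{Mo01} N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem[Mo22]{Mo22} N.~Monod, \emph{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. 32 (2022).

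\bibitem[MN]{MN} N.~Monod and S.~Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023).

\bibitem[Ni]{Ni} M.~Nitsche, \emph{Higher-degree bounded cohomology of transformation groups}, arXiv:2105.08698.

\bibitem[RZ]{RZ} L.~Ribes and P.~A. Zalesskii, \emph{On the profinite topology on a free group}, Bull. London Math. Soc. 25 (1993).

\bibitem[Ro]{Ro} C.~Rosendal, \emph{Finitely approximable groups and actions, Parts I and II}, J. Symbolic Logic 76 (2011).

\bibitem[So]{So} S.~Solecki, \emph{Extending partial isometries}, Israel J. Math. 150 (2005).

\end{thebibliography}

\end{document}
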